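\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

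\title{Compactifying Lagrangian fibrations from codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for a quasi-projective Lagrangian fibration to be compactified by a symplectic variety. Over a given normal base, all obstructions lie over points of codimension one. In particular, a proper Lagrangian fibration defined outside codimension two always extends, with no need for the extendability hypothesis of Sacc\`a's compactification theorem. For a non-proper fibration defined outside codimension two in a projective base, the only obstruction is uniruledness. As applications, we obtain a criterion for abelian schemes in terms of N\'eron models, and we show that a compactification exists over some projective base if and only if the symplectic form is extendable and the Kodaira dimension is zero. That base is then unique.
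\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question. It was raised by Sacc\`a \cite[Question 1.1]{Sac} for smooth compactifications, and studied by her for singular ones.

\begin{question}\label{question}
Let $\pi_U\colon M_U\to U$ be a Lagrangian fibration over an open subset of a normal variety $B$. Which conditions are necessary and sufficient for $\pi_U$ to extend to a Lagrangian fibration $M\to B$ of a possibly singular symplectic variety?
\end{question}

As in \cite{Sac}, we allow $\pi_U$ to be a \emph{partial} Lagrangian fibration: it is surjective, but need only be proper over a dense open subset of $U$. We write $\sigma$ for the symplectic form and $2n$ for the dimension of $M_U$. Sacc\`a's main theorem \cite[Theorem 1]{Sac} says that a $\Q$-factorial terminal $M_U$ has a $\Q$-factorial terminal symplectic compactification over $B$, provided that
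\begin{enumerate}
\item[(a)] $B\setminus U$ has codimension at least two, and
\item[(b)] $\sigma$ is \emph{extendable}, that is, regular on a smooth projective variety birational to $M_U$.
\end{enumerate}
Hypothesis (b) concerns every divisor at infinity, including those over the deepest strata of $B\setminus U$, where nothing is known about the fibration. It is hard to check directly, and in practice it is obtained by constructing $\sigma$ from an algebraic cycle; see \cite[\S3]{Sac} and the survey \cite{BMS}.

Our first result shows that these strata impose no condition. Say that $\sigma$ is \emph{minimal} over a prime divisor $D\subset B$ if, on a smooth birational model of $M_U$ which is projective over $B$, the volume form $\sigma^n$ has no pole along the divisors dominating $D$, and $\sigma$ is regular and non-degenerate along one of them.

\begin{thmintro}\label{thm1}
Let $B$ be a normal quasi-projective variety, let $U\subset B$ be any non-empty open subset, and let $\pi_U\colon M_U\to U$ be a partial Lagrangian fibration.
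\begin{enumerate}
\item There is a symplectic compactification of $\pi_U$ over $B$ if and only if $\sigma$ is minimal over every prime divisor of $B$.
\item If \textup{(a)} holds and $\pi_U$ is proper, such a compactification always exists.
\item If \textup{(a)} holds and $B$ is projective, it exists if and only if $M_U$ is not uniruled.
\item If a compactification exists and $M_U$ is $\Q$-factorial and terminal, then there is a $\Q$-factorial terminal one. Any such compactification is smooth if and only if $M_U$ is birational over $B$ to a symplectic manifold which is projective over $B$.
\end{enumerate}
\end{thmintro}

Conditions (a) and (b) imply minimality, so (1) and (4) contain Sacc\`a's existence theorem. Part (2) is a Hartogs theorem. It assumes nothing on the singularities of $B$, on the discriminant, or on multiple fibers. It also applies to fibrations of Hitchin type over an affine base, for which (b) fails. Part (3) says that uniruledness, which Sacc\`a points out as an obstruction, is the only one under (a). In particular (b) is a consequence of (a) when $B$ is projective and $M_U$ is not uniruled. Properness cannot be omitted from (2), by Example \ref{ex-uniruled}.

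Under (a) the construction is also explicit. If any compactification exists, then for every ample line bundle $L$ on $M_U$ one is given by
\begin{equation}\label{eq-proj}
M_L=\Proj_B\bigoplus_{m\ge0}j_*\pi_{U*}L^{m},\qquad j\colon U\hookrightarrow B .
\end{equation}

The new ingredient is the special K\"ahler form $\omega$ on the base. Because $\sigma$ is closed, $\omega$ is a closed positive $(1,1)$-form, and closed positive $(1,1)$-currents extend across codimension two. This bounds the mass of $\omega$ on every ramified cover of every blow-up of $B$. The asymptotics of the Hodge metric then force $\omega^n$ to be integrable, which means that $\sigma^n$ has no poles.

Our first application makes the criterion concrete for abelian schemes. For a prime divisor $D\subset B$, let $\mc N_D$ be the N\'eron model of the generic fiber over $\mc O_{B,D}$.

\begin{thmintro}\label{thm2}
Let $A\to U$ be an abelian scheme over a smooth dense open subset of a normal quasi-projective variety $B$. Let $\sigma$ be a symplectic form on $A$ for which the fibers and the zero section are Lagrangian. Then $A$ has a symplectic compactification over $B$ if and only if the isomorphism $\Lie A\to\Omega^1_U$ given by $\sigma$ extends to an isomorphism $\Lie\mc N_D\to\Omega^1_{B,D}$ for every prime divisor $D\subset B$.
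\end{thmintro}

The same argument shows that (a) alone suffices for torsors under semi-abelian schemes (Corollary \ref{cor-torsor}).

The second application concerns the choice of $B$. An example in \cite[\S2]{Sac} shows that (a) cannot simply be dropped while the base is kept fixed. We determine what happens when the base may change. Here $\kappa(M_U)$ is the Kodaira dimension of a smooth projective birational model.

\begin{thmintro}\label{thm3}
A partial Lagrangian fibration $M_U\to U$ has a symplectic compactification over some normal projective variety $B\supset U$ if and only if $\sigma$ is extendable and $\kappa(M_U)=0$. The variety $B$ is then unique.
\end{thmintro}

We do not obtain an intrinsic criterion for the compactification to be smooth. Example \ref{ex-smooth} shows that Theorem \ref{thm1}(2) has no analogue for smooth compactifications, even when $B\setminus U$ is a finite set.

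\subsection*{Relation to other work}
The idea of contracting the boundary by a relative minimal model program is due to Sacc\`a, building on Lai \cite{Lai}. Proposition \ref{prop-volume} is a variant of her argument. The version of her theorem in Liu--Liu--Xu \cite{LLX} also assumes (a) and (b). For projective $B$, the smoothness criterion in Theorem \ref{thm1}(4) is already in \cite{Sac}. The general case is a short consequence of a theorem of Namikawa \cite{Nam}.

Kim \cite{Kim}, Koll\'ar \cite{Kol} and Engel--Filipazzi--Greer--Mauri--Svaldi \cite{EFGMS} study N\'eron models, twists and Albanese fibrations, and \cite{Kol,EFGMS} extend Sacc\`a's results on these. They start from a fibration that is already proper over the whole base. For special K\"ahler geometry see Freed \cite{Fre}. Li and Tosatti \cite{LT} treat $\omega$ as a closed positive current on the base of a given compact hyper-K\"ahler manifold. That closed forms extend over singularities more readily than arbitrary ones was observed by van Straten and Steenbrink \cite{SS}.

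The construction of the base in Theorem \ref{thm3} follows Matsushita's approach to almost holomorphic fibrations \cite{Mat14}. It requires a case of the abundance conjecture, Proposition \ref{prop-abundant}. A proof of the general conjecture has recently been announced in preprints of OpenAI \cite{OAI}; see also \cite{LA}. We do not use these, and we deduce the case we need from published results.

\subsection*{Structure of the paper}
Section \ref{sect-proof} proves Theorem \ref{thm1}, granting a statement on poles that is established in Section \ref{sect-sk}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sect-neron} and \ref{sect-base}.

\section{Proof of Theorem \ref{thm1}}\label{sect-proof}

Varieties are complex and quasi-projective, symplectic forms are algebraic and closed, and boundaries have rational coefficients. A \emph{contraction} is a projective surjective morphism of normal varieties with connected fibers. For singularities of pairs we follow \cite{KM}.

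\begin{defin}
A \emph{symplectic variety} is a normal variety with a symplectic form on its smooth locus which extends to a regular form on a resolution \cite{Bea}. A \emph{Lagrangian fibration} is a contraction from a symplectic variety whose general fiber is Lagrangian. A \emph{partial Lagrangian fibration} is a surjective morphism $\pi_U\colon M_U\to U$ from a symplectic variety to a normal variety which is a Lagrangian fibration over a dense open subset.

If $U$ is a dense open subset of a normal variety $B$, a \emph{symplectic compactification over $B$} is a Lagrangian fibration $M\to B$ such that $M$ contains $M_U$ as an open subset, compatibly with $\pi_U$ and with the symplectic forms.
\end{defin}

A general fiber $F$ of $\pi_U$ is projective with canonical singularities, and $\sigma$ identifies the tangent bundle of $F^{sm}$ with its conormal bundle, which is trivial. So $F$ is smooth by \cite[Theorem 6.1]{GKKP}, and it is an abelian variety. We denote by $B^\circ\subset U^{sm}$ a dense open subset over which $\pi_U$ is a smooth projective morphism $M^\circ\to B^\circ$. We shrink $B^\circ$ when convenient.

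\begin{defin}\label{def-minimal}
A \emph{model} is a smooth variety $X$ with a projective morphism $f\colon X\to B$ and a birational map $X\dashrightarrow M_U$ over $B$. The form $\sigma$ is \emph{minimal} over a prime divisor $D\subset B$ if, on some model, $\ord_E(\sigma^n)\ge0$ for all prime divisors $E$ dominating $D$, and $\sigma$ is regular and non-degenerate at the generic point of one such $E$.
\end{defin}

\begin{rem}\label{rem-model}
Over any open subset of $B$, all models have the same regular forms. Comparing with $M^\circ$, we see that $\sigma$ has no poles along divisors dominating $B$. Moreover, where $\sigma^n$ is regular on a model, it vanishes along every exceptional divisor over that model. So a divisor with $\ord_E(\sigma^n)=0$ centered there already lies on the model. Hence minimality can be tested on any one model.
\end{rem}

We use the following results of the minimal model program (mmp).
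\begin{enumerate}
\item[(M1)] Let $X\to B$ be a contraction and $(X,\Delta)$ a $\Q$-factorial klt pair with $K_X+\Delta\sim_\Q N\ge0$. Suppose that $N$ is \emph{very exceptional}: it does not dominate $B$, and every prime divisor of $B$ is dominated by a prime divisor not contained in $\Supp N$. Then the mmp with ample scaling over $B$ terminates and contracts all components of $N$ \cite[Theorem 1.8]{Bir}.
\item[(M2)] A klt pair $(X,\Delta)$, projective over a base, with $\Delta$ relatively big and $K_X+\Delta$ relatively pseudo-effective, has a relative good minimal model. If $X$ is $\Q$-factorial, the mmp with scaling reaches it. Klt pairs have $\Q$-factorial terminalizations and small $\Q$-factorializations \cite{BCHM}.
\item[(M3)] A klt pair, projective over a base, has a relative good minimal model if its very general fiber has a good minimal model. This is \cite[Theorem 2.12]{HX} together with finite generation for klt pairs.
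\end{enumerate}

The first step is to see that only the poles of the volume form matter.

\begin{prop}\label{prop-volume}
Suppose that \textup{(a)} holds and that $\sigma^n$ is regular on a model. Then for every ample line bundle $L$ on $M_U$, the scheme $M_L$ of \eqref{eq-proj} is a symplectic compactification over $B$. In particular, $\sigma$ is regular on every model.
\end{prop}

\begin{proof}
Choose a model $X$ containing $M_U^{sm}$ as the complement of a simple normal crossing divisor $E$. Since $M^\circ\to B^\circ$ is proper, $E$ does not dominate $B$. By (a) and the surjectivity of $\pi_U$, each prime divisor of $B$ is dominated by a divisor of $M_U^{sm}$. Thus $E$ is very exceptional. By assumption
\[
K_X+\tfrac12E\sim_\Q N:=\dv(\sigma^n)+\tfrac12E
\]
is effective with support $E$. Run the mmp of (M1). A curve on which $N$ is negative lies in $\Supp N$, so no step affects $M_U^{sm}$. We obtain a $\Q$-factorial klt variety $X'$, projective over $B$, in which the complement of $M_U^{sm}$ has codimension at least two. In particular $K_{X'}\sim0$.

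Let $L'$ be the divisor class on $X'$ extending $L$. Its section algebra over $B$ is the algebra in \eqref{eq-proj}. It is big over $B$, so $L'\sim_{\Q,B}\Gamma\ge0$. By (M2) applied to $(X',\eps\Gamma)$ for small $\eps>0$, the algebra is finitely generated and $M_L$ is the log canonical model of this pair over $B$. Hence $M_L$ is klt with $K_{M_L}\sim0$, and $X'\dashrightarrow M_L$ is birational and extracts no divisor.

As $L$ is ample, the canonical map $M_U\to M_L$ is an open immersion. Its complement contains no divisor, so $\sigma$ extends to a symplectic form on $M_L^{sm}$. Forms on the smooth locus of a klt variety extend to a resolution \cite[Theorem 1.4]{GKKP}. So $M_L$ is symplectic.
\end{proof}

The second step is the following result, whose proof occupies Section \ref{sect-sk}.

\begin{thm}\label{thm-poles}
Let $f\colon X\to B$ be a model and $Z\subset B$ a closed subset of codimension at least two. If $\sigma$ is regular on $f^{-1}(B\setminus Z)$, then $\sigma^n$ is regular on $X$.
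\end{thm}

\begin{proof}[Proof of Theorem \ref{thm1}]
(1) If $M$ is a symplectic compactification, a resolution of $M$ is a model on which minimality is evident.

Conversely, assume minimality, and suppose first that (a) holds. The image $Z\subset B$ of the polar divisor of $\sigma^n$ on a model $X$ has codimension at least two. Proposition \ref{prop-volume}, applied over $B\setminus Z$, shows that $\sigma$ is regular on $f^{-1}(B\setminus Z)$. By Theorem \ref{thm-poles}, $\sigma^n$ is regular on $X$. Now Proposition \ref{prop-volume} applies over $B$.

In general, let $D_1,\dots,D_k$ be the prime divisors contained in $B\setminus U$. Let $E_i$ be a divisor dominating $D_i$ along which $\sigma$ is regular and non-degenerate. Choose a normal variety $\ov M\supset M_U$ which is projective over $B$. The centers of the $E_i$ on $\ov M$ are disjoint from $M_U$. After repeatedly blowing up these centers and normalizing \cite[Lemma 2.45]{KM}, we may assume that the $E_i$ are divisors on $\ov M$. Let $M'\subset\ov M$ be the union of $M_U$ and the set of smooth points at which $\sigma$ is regular and non-degenerate. Its image in $B$ is constructible and contains all points of codimension at most one. So the image contains an open subset $U'\supset U$ satisfying (a). The part $M_{U'}$ of $M'$ over $U'$ is a partial Lagrangian fibration containing $M_U$, and the first case applies to it.

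(2) A resolution of $M_U$ is a model over $U$, so $\sigma$ is minimal over every prime divisor meeting $U$. Apply (1).

(3) A resolution of a projective symplectic variety has a non-zero canonical form, so it is not uniruled. For the converse, let $X_0$ be a good minimal model over $B$ of a model $X$, given by (M3). It is terminal. Its relative canonical model is a contraction $g\colon X_0\to B_0$ with $B_0\to B$ birational, and $K_{X_0}\sim_\Q g^*\Lambda$ for a $\Q$-Cartier divisor $\Lambda$. On the generic fiber of $g$, the divisor of $\sigma^n$ is effective and $\Q$-trivial, hence zero. A rational function with no zeros or poles on the generic fiber comes from the base. So we may choose $\Lambda$ such that
\begin{equation}\label{eq-lambda}
\dv(\sigma^n)=g^*\Lambda\quad\text{on }X_0 .
\end{equation}
For a prime divisor $D\subset B$, let $\lambda_D$ be the coefficient in $\Lambda$ of its strict transform. Let $E$ be a divisor of $M_U$ dominating $D$, with discrepancy $a(E,X_0)\ge0$. Then
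\[
0=\ord_E(\sigma^n)=a(E,X_0)+\lambda_D\ord_E(\pi_U^*D),
\]
so $\lambda_D\le0$. Let $H$ be ample on $B$, with pullback $H_0$ to $X_0$, let $H'$ be ample on $X_0$, and let $F$ be a general fiber. Then
\[
K_{X_0}\cdot H_0^{n-1}\cdot H'^{\,n}=(H'^{\,n}\cdot F)\sum_D\lambda_D\,(D\cdot H^{n-1}).
\]
If $M_U$ is not uniruled, then $K_{X_0}$ is pseudo-effective \cite{BDPP}, so the left side is non-negative and every $\lambda_D$ vanishes. As $X_0$ is terminal, $\sigma^n$ has no pole along any divisor dominating a divisor of $B$. Together with (a), this gives minimality.

(4) If $M_U$ is $\Q$-factorial and terminal, so is the variety $M_{U'}$ in the proof of (1). A $\Q$-factorial terminalization $M$ of a compactification of $M_{U'}$ is symplectic. Over $M_{U'}$ it is small, because $M_{U'}$ is terminal, and so it is an isomorphism there, because $M_{U'}$ is $\Q$-factorial.

Now let $M$ be any $\Q$-factorial terminal compactification, and suppose it is birational over $B$ to a symplectic manifold $M''$ projective over $B$. Both are minimal models over $B$, so they are isomorphic in codimension one \cite[Theorem 3.52]{KM}. Let $\Gamma\subset M$ be the transform of a general very ample divisor of $M''$. It is movable, so the $(K_M+\eps\Gamma)$-mmp with scaling over $B$ is a finite sequence of flops. Its output has a small morphism to the $\Q$-factorial variety $M''$, and so equals $M''$. By \cite[Corollary 31]{Nam}, if one projective $\Q$-factorial terminalization of an affine symplectic variety is smooth, then all are. So each flop preserves smoothness, and $M$ is smooth. The converse is trivial.
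\end{proof}

\begin{example}\label{ex-uniruled}
Let $S\to\P^1$ be a relatively minimal rational elliptic surface with a section. Let $\sigma$ be a $2$-form whose divisor is $-F$, for a smooth fiber $F$. Blow up a point of $F$ and remove the strict transform of $F$. The form is symplectic on the resulting surface, which still surjects onto $\P^1$. This partial Lagrangian fibration satisfies (a), but it is rational, so it has no symplectic compactification.
\end{example}

\begin{example}\label{ex-smooth}
Let $S\to\P^1$ be an elliptic K3 surface with a section of order two. Translation by this section is a symplectic involution with eight fixed points. For $n\ge2$, let $M\to(\P^1)^n$ be the quotient of $S^n$ by the diagonal involution. It is $\Q$-factorial and terminal, with $8^n$ singular points. Over the complement of a finite set it is a proper Lagrangian fibration with smooth total space. By Theorem \ref{thm1}(4), this fibration has no smooth symplectic compactification over $(\P^1)^n$.
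\end{example}

\section{The special K\"ahler form}\label{sect-sk}

Fix a model $f\colon X\to B$ containing $M^\circ$, and let $h$ be the Fubini--Study form of an embedding of $X$ in a projective space. The Hodge bundle $\mc F=f_*\Omega^1_{M^\circ/B^\circ}$ carries the Hodge metric
\[
\langle\alpha,\beta\rangle=i\int_F\alpha\wedge\ov\beta\wedge h^{n-1}.
\]
Lifting a tangent vector of $B^\circ$, contracting it with $\sigma$, and restricting to the fiber $F$ defines an isomorphism $\theta\colon T_{B^\circ}\to\mc F$.

\begin{defin}
The \emph{special K\"ahler form} on $B^\circ$ is the fiber integral $\omega=f_*(\sigma\wedge\ov\sigma\wedge h^{n-1})$.
\end{defin}

It is closed, since $\sigma$ and $h$ are. Let $w_1,\dots,w_n$ be local coordinates on $B^\circ$, and set $\theta_j=\theta(\partial/\partial w_j)$. As the fibers are Lagrangian, $\sigma=\sum dw_j\wedge\wt\theta_j$ for smooth $(1,0)$-forms $\wt\theta_j$ that restrict to $\theta_j$ on the fibers. Therefore
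\begin{equation}\label{eq-omega}
\omega=i\sum_{j,k}\langle\theta_j,\theta_k\rangle\,dw_j\wedge d\ov w_k,\qquad f_*(\sigma^n\wedge\ov\sigma^n)=c\,\omega^n,
\end{equation}
with a constant $c>0$. For the second formula, replace $h|_F$ by the flat form in its class. One then sees that $\int_F\theta_1\wedge\dots\wedge\theta_n\wedge\ov\theta_1\wedge\dots\wedge\ov\theta_n$ is a fixed multiple of $\det\langle\theta_j,\theta_k\rangle$.

We need a classical estimate.

\begin{lemma}\label{lemma-frame}
Consider a polarized family of abelian varieties over the locus $s\ne0$ in a polydisc with coordinates $(s,z_2,\dots,z_n)$, with unipotent monodromy. Its Hodge bundle has a holomorphic frame $e_1,\dots,e_n$, dual to monodromy-invariant real $1$-cycles, whose Gram matrix $G$ satisfies
\[
C^{-1}I\le G\le C\,\bigl|\log|s|\bigr|\,I
\]
near the origin, for some $C>0$.
\end{lemma}

\begin{proof}
The logarithm of the monodromy on $H_1(F,\mathbb R)$ has square zero. Choose a symplectic basis $a_i,b_i$ such that the span of the $a_i$ lies between its image and its kernel. Let $e_i$ be the holomorphic $1$-forms dual to the $a_i$. By the nilpotent orbit theorem \cite{Sch73}, their matrix of $b$-periods is
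\[
\tau=\frac{\log s}{2\pi i}\,S+\tau_0,
\]
where $S\ge0$ is a constant real symmetric matrix and $\tau_0$ is holomorphic across $s=0$. The matrix $G$ is a constant multiple of $\im\tau$, which gives the upper bound. For a real unit vector $v$, the function $v^t(\im\tau)v$ is superharmonic in $s$. It is thus bounded below by its minimum on a circle $|s|=r$. That minimum is bounded away from zero, uniformly in $v$ and in small $z$.
\end{proof}

We say that a form is \emph{locally integrable} if its coefficients are.

\begin{thm}\label{thm-sk}
Suppose that $\omega$ is locally integrable on $B\setminus Z$, where $Z$ is a closed subset of codimension at least two containing the singular locus of $B$. Then $\sigma^n$ is regular on $X$.
\end{thm}

\begin{proof}
The statement is local on $B$, so we may assume that $B$ is affine. Choose a finite surjective morphism $p\colon B\to\C^n$, and enlarge $Z$ so that $Z=p^{-1}(p(Z))$.

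We first dominate $\omega$ by the Levi form of a plurisubharmonic function. By the Skoda--El Mir theorem \cite[III.2.3]{Dem}, a closed positive current with locally finite mass near an analytic subset stays closed when extended by zero. So $\omega$ defines a closed positive current on $B\setminus Z$, and $p_*\omega$ is a closed positive $(1,1)$-current on $\C^n\setminus p(Z)$. Such a current extends, as a closed positive current, across an analytic subset of codimension at least two \cite{Har}. The extension is $i\partial\ov\partial\varphi$ for a plurisubharmonic function $\varphi$ on $\C^n$.

Let $V\subset\C^n\setminus p(Z)$ be a dense Zariski open subset over which $p$ is \'etale and such that $p^{-1}(V)\subset B^\circ$. Then $\varphi$ is smooth on $V$, and on $p^{-1}(V)$ we have
\begin{equation}\label{eq-dom}
0\le\omega\le p^*p_*\omega=i\partial\ov\partial(\varphi\circ p).
\end{equation}
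Let $\psi$ be a holomorphic map from a polydisc to $B$ whose image meets $p^{-1}(V)$. The function $\varphi\circ p\circ\psi$ is plurisubharmonic and not identically $-\infty$, so its Levi form has locally finite mass. By \eqref{eq-dom}, it follows that
\begin{equation}\label{eq-int}
\psi^*\omega\text{ is locally integrable on the whole polydisc.}
\end{equation}

Now let $E\subset X$ be a prime divisor not dominating $B$. The restriction of $\ord_E$ to $\C(B)$ is a multiple of a divisorial valuation. So there is a resolution $B'\to B$ such that $E$ dominates a divisor $D'\subset B'$. Let $x\in E$ be a general point, at which $X\dashrightarrow B'$ is defined. Choose a polydisc $P\subset B'$ centered at the image of $x$, with coordinates $(t,z_2,\dots,z_n)$, such that $D'=\{t=0\}$ and $P\setminus D'\subset B^\circ$. By the monodromy theorem, the monodromy becomes unipotent on a cover $P'\to P$ given by $t=s^N$. Let $\psi\colon P'\to B$ be the composite map.

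Use $(s,z_2,\dots,z_n)$ as the coordinates $w_j$ in \eqref{eq-omega}, and write $\theta_j=\sum_k g_{jk}e_k$ in the frame of Lemma \ref{lemma-frame}. By \eqref{eq-int}, each $\|\theta_j\|^2$ is integrable near the origin. By the lower bound on $G$, the holomorphic functions $g_{jk}$ are square integrable, so they extend holomorphically across $s=0$. The upper bound on $G$ then gives
\[
\det\langle\theta_j,\theta_k\rangle=O\bigl(\,\bigl|\log|s|\bigr|^n\bigr).
\]
So $\psi^*\omega^n$ is integrable near the origin of $P'$, and $\omega^n$ is integrable near the center of $P$. By \eqref{eq-omega}, $\sigma^n\wedge\ov\sigma^n$ is integrable near $x$. A square integrable meromorphic form of top degree has no poles. Hence $\ord_E(\sigma^n)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-poles}]
By Remark \ref{rem-model} we may use the model fixed in this section. We may also assume that $Z$ contains the singular locus of $B$. Let $K$ be a compact subset of a chart of $B\setminus Z$, with Euclidean K\"ahler form $\beta$. Then
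\[
\int_{K\cap B^\circ}\omega\wedge\beta^{n-1}=\int_{f^{-1}(K)}\sigma\wedge\ov\sigma\wedge h^{n-1}\wedge f^*\beta^{n-1}.
\]
The right side is the integral of a smooth form over a compact set, so it is finite. As $\omega$ is positive, it is locally integrable on $B\setminus Z$, and Theorem \ref{thm-sk} applies.
\end{proof}

\section{Applications I: N\'eron models}\label{sect-neron}

The generic fiber of a partial Lagrangian fibration is a torsor under an abelian variety $A_K$ over $K=\C(B)$. For a prime divisor $D\subset B$, let $\mc N_D$ be the N\'eron model of $A_K$ over $\mc O_{B,D}$, and let $\mc N_D^0$ be its identity component \cite{BLR}. The equation $\iota_v\sigma=\pi_U^*\phi(v)$ defines an isomorphism $\phi\colon\Lie A_K\to\Omega^1_{K/\C}$. Up to sign, it is the transpose of $\theta$.

\begin{lemma}\label{lemma-neron}
If $\phi(\Lie\mc N_D)\subset\Omega^1_{B,D}$ for every prime divisor $D\subset B$, then $\sigma^n$ is regular on every model.
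\end{lemma}

\begin{proof}
By Theorem \ref{thm-sk}, it is enough to show that $\omega$ is locally integrable on a Zariski neighborhood of the generic point of each divisor $D\subset B\setminus B^\circ$. Let $t$ be a uniformizer of $R=\mc O_{B,D}$. Choose $N$ such that $A_K$ has semi-abelian reduction over $R'=R[s]/(s^N-t)$, and let $\mc N'$ be the N\'eron model over $R'$.

By \cite[Theorem 4.2]{Edi}, $\mc N_D$ is the fixed locus of $\mu_N$ in the Weil restriction of $\mc N'$ to $R$. So $\Lie\mc N_D=(\Lie\mc N')^{\mu_N}$. The $R'$-module $\Lie\mc N'$ has a basis of eigenvectors, each of which becomes invariant after multiplication by some $s^a$ with $0\le a<N$. Thus
\[
s^{N-1}\Lie\mc N'\subset R'\cdot\Lie\mc N_D .
\]
Let $\xi$ be a vector field on $B$, regular at the generic point of $D$. By hypothesis $\theta(\xi)$ maps $\Lie\mc N_D$ to $R$. Hence $s^{N-1}\theta(\xi)$ is a regular invariant differential on $\mc N'$.

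Spread out the identity component of $\mc N'$ to a semi-abelian scheme, and work near any point of $\{s=0\}$ in the resulting open set. The coefficients of $s^{N-1}\theta(\xi)$ in the frame of Lemma \ref{lemma-frame} are its periods over invariant cycles. Invariant cycles extend to cycles of the semi-abelian special fibers, so these periods are holomorphic across $s=0$. Therefore
\[
\|\theta(\xi)\|^2=O\bigl(|t|^{-2+2/N}\,\bigl|\log|t|\bigr|\bigr),
\]
which is locally integrable. We conclude by \eqref{eq-omega}.
\end{proof}

\begin{cor}\label{cor-torsor}
Let $\pi_U$ be a partial Lagrangian fibration satisfying \textup{(a)}. Suppose that for every prime divisor $D\subset B$, the action of $A_K$ extends to an action of $\mc N_D^0$ on $M_U\times_B\Spec\mc O_{B,D}$. Then $\pi_U$ has a symplectic compactification over $B$. This applies in particular if $M_U$ is a torsor under a semi-abelian scheme over $U$.
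\end{cor}

\begin{proof}
An element $v\in\Lie\mc N_D$ gives a vector field on $M_U$ which is regular over the generic point of $D$. So $\pi_U^*\phi(v)=\iota_v\sigma$ is regular along a divisor $E$ dominating $D$. At a general point of $E$, the map $\pi_U$ has the form $(s,z,w)\mapsto(s^m,z)$, so a $1$-form with a pole along $D$ pulls back to one with a pole along $E$. Thus $\phi(v)\in\Omega^1_{B,D}$. Apply Lemma \ref{lemma-neron} and Proposition \ref{prop-volume}. Finally, a semi-abelian model of $A_K$ over $\mc O_{B,D}$ is equal to $\mc N_D^0$ \cite[7.4/3]{BLR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\phi(\Lie\mc N_D)=\Omega^1_{B,D}$ for all $D$. By Lemma \ref{lemma-neron}, $\sigma^n$ is regular on every model. Spread out $\mc N_D^0$ to a smooth group scheme $\mc G$ over a neighborhood $V$ of the generic point of $D$, on which $\phi$ identifies $\Lie\mc G$ with $T^*V$. The exponential map $T^*V\to\mc G$ is a surjective local biholomorphism. Since the zero section is Lagrangian, over $V\cap U$ it pulls $\sigma$ back to the canonical symplectic form, up to sign; these are the action-angle coordinates \cite{DM}. So $\sigma$ is regular and non-degenerate on all of $\mc G$. The divisor $\mc G|_D$ shows that $\sigma$ is minimal over $D$, and Theorem \ref{thm1}(1) applies.

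Conversely, let $M$ be a symplectic compactification. Then $\sigma$ is regular on every model, hence on $\mc N_D$. This gives $\phi(\Lie\mc N_D)\subset\Omega^1_{B,D}$. For the other inclusion, let $z\in\mc O_{B,D}$. Its Hamiltonian vector field on $M$ is tangent to the fibers, and it lifts to the functorial resolution $X\to M$ \cite[Corollary 4.7]{GKK}. On the generic fiber it is $\pm\phi^{-1}(dz)$. Over $\mc O_{B,D}$ the zero section extends to $X$, and it lies in the smooth locus of $X\to B$ \cite[3.1/2]{BLR}. That locus maps to $\mc N_D$ by the N\'eron property. Applying the differential of this map to our vector field along the zero section, we find $\phi^{-1}(dz)\in\Lie\mc N_D$.
\end{proof}

\section{Applications II: modifying the base}\label{sect-base}

In this section we prove Theorem \ref{thm3}. A pseudo-effective $\Q$-Cartier divisor on a normal projective variety is \emph{abundant} if its Iitaka dimension $\kappa$ equals its numerical dimension $\kappa_\sigma$. (The subscript is Nakayama's notation and does not refer to the symplectic form.) Neither dimension decreases when an effective divisor is added. Both are unchanged by pullback under surjective morphisms, and by adding an effective exceptional divisor to a birational pullback \cite[Chapters II and V]{Nak}. We need three more results, for a projective klt pair $(V,\Gamma)$.
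\begin{enumerate}
\item[(M4)] The pair has a good minimal model if and only if $K_V+\Gamma$ is abundant \cite[Theorem 4.3]{GL}.
\item[(M5)] If $K_V+\Gamma\sim_\Q r^*\Lambda$ for a contraction $r\colon V\to W$, then $\Lambda\sim_\Q K_W+\Gamma_W$ for a klt pair $(W,\Gamma_W)$ \cite[Theorem 0.2]{Amb}.
\item[(M6)] If $V$ has maximal Albanese dimension, then the pair has a good minimal model \cite{Fuj13,BC}.
\end{enumerate}

\begin{lemma}\label{lemma-abundant}
Let $(V,\Gamma)$ be a projective klt pair with $V$ smooth, let $r\colon V\to W$ be a contraction, and let $H$ be an ample $\Q$-divisor on $W$. Suppose that $K_V+\Gamma$ has $\kappa=\kappa_\sigma=0$ on a very general fiber of $r$. If $K_V+\Gamma+r^*H$ is pseudo-effective, then it is abundant.
\end{lemma}

\begin{proof}
By (M4) and (M3), $(V,\Gamma)$ has a good minimal model over $W$. Its relative canonical model $W'\to W$ is birational. By (M5), our divisor has the same $\kappa$ and $\kappa_\sigma$ as $K_{W'}+\Gamma_{W'}+H'$, where $(W',\Gamma_{W'})$ is klt and $H'$ is the pullback of $H$. Since $H'$ is big and semiample, it can be absorbed into a big klt boundary. Apply (M2).
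\end{proof}

Fix a normal projective variety $\ov U\supset U$ and a model $X\to\ov U$. As in \eqref{eq-lambda}, a good minimal model of $X$ over $\ov U$ gives a contraction $g\colon X_0\to S_0$, with $X_0$ terminal, $S_0$ birational to $U$, and $K_{X_0}\sim_\Q g^*\Lambda$. An abelian variety is its own unique minimal model. So, after shrinking $B^\circ$, the restriction of $g$ over $B^\circ$ is $M^\circ\to B^\circ$. Below, monodromy refers to the first cohomology of these fibers.

\begin{lemma}\label{lemma-monodromy}
Let $D\subset S_0$ be a prime divisor such that $(X_0,g^*D)$ is log canonical over the generic point of $D$. If the local monodromy around $D$ is finite, then it is trivial.
\end{lemma}

\begin{proof}
Cutting by general hyperplanes, we reduce to the case where the base is a smooth curve and $D=\{t=0\}$ is a point. The special fiber is reduced, so after an \'etale base change there is a section. Let $N$ be the order of the monodromy, and make the base change $t=s^N$. The new total space $X'$ is normal, and $\mu_N$ acts trivially on its special fiber $F'$, which is reduced. The pair $(X',F')$ is log canonical \cite[Proposition 5.20]{KM}, and $K_{X'}+F'$ is $\Q$-trivial over the base.

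The generic fiber now extends to an abelian scheme $\mc A$ with an action of $\mu_N$. The original monodromy is given by the action of $\mu_N$ on the cohomology of the special fiber $\mc A_0$. A generator of $\mc O(K_{\mc A}+\mc A_0)$, viewed as a rational section of $\mc O(K_{X'}+F')$, has a divisor which is supported on $F'$ and is numerically trivial over the base. This divisor is therefore $cF'$ for some $c$. The log discrepancies of a divisor $E$ over the special fiber are then related by
\[
a_{\log}(E;\mc A,\mc A_0)=a_{\log}(E;X',F')+c\,\ord_E(s).
\]
Taking for $E$ a component of $F'$ gives $c\ge0$, and taking $E=\mc A_0$ gives $c\le0$. So every component of $F'$ is a log canonical place of $(\mc A,\mc A_0)$. The only such place is $\mc A_0$. Thus $\mc A_0$ is equivariantly birational to $F'$, and $\mu_N$ acts trivially on it.
\end{proof}

\begin{prop}\label{prop-abundant}
If $\sigma$ is extendable, then $X$ has a good minimal model.
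\end{prop}

\begin{proof}
\emph{Step 1: passing to the base.} Choose a resolution $\mu\colon S\to S_0$ such that $S\setminus B^\circ$ is a simple normal crossing divisor and the period map extends to a morphism from $S$ to the Baily--Borel compactification of the moduli space of polarized abelian varieties. Let $\rho\colon S\to Q$ be the Stein factorization of this morphism. The canonical bundle formula for abelian fibrations (\cite{Fuj03}; see also \cite[\S3]{EFGMS}) reads
\[
\mu^*\Lambda\sim_\Q K_S+\Delta_S+J .
\]
Here $J$ is the pullback of an ample $\Q$-divisor on $Q$, and $\Delta_S$ is supported on $S\setminus B^\circ$ with coefficients less than $1$. Along a divisor $D$ which is not $\mu$-exceptional, the coefficient of $\Delta_S$ is non-negative. It is zero exactly when $(X_0,g^*D)$ is log canonical over the generic point of $D$.

Define $\Delta\ge\Delta_S$ by raising the coefficients of all $\mu$-exceptional divisors into the interval $(0,1)$. Then $(S,\Delta)$ is klt, and
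\[
P:=K_S+\Delta+J
\]
has the same $\kappa$ and $\kappa_\sigma$ as $K_X$. We have $\kappa(P)\ge0$, because $\sigma^n$ is regular on $X$. By (M4) it suffices to show that $P$ is abundant.

\emph{Step 2: the fibers of the period map.} Let $Y$ be a general fiber of $\rho$. The period map is constant on $Y\cap B^\circ$, so the monodromy group there is finite. Let $\nu\colon\wt Y\to Y$ be the normal finite cover defined by the kernel of the monodromy representation. A component of $S\setminus B^\circ$ that meets $Y$ does so transversally, and hence has finite local monodromy. By Lemma \ref{lemma-monodromy} and purity of the branch locus, $\nu$ is \'etale outside $\Supp\Delta$.

We claim that $\wt Y$ has maximal Albanese dimension. Over $\nu^{-1}(B^\circ)$ the variation of Hodge structure is constant, equal to $H^1(F)$ for a fixed abelian variety $F$. So the restriction of $\theta$ is $\sum\alpha_i\otimes e_i$, where the $e_i$ form a basis of $H^{1,0}(F)$. Since $\theta$ is injective, the $1$-forms $\alpha_i$ generate the cotangent space at a general point. Choose a smooth projective $Y'$, generically finite over $\wt Y$, over which the family acquires a rational section. The family is then birational to $Y'\times F$. The regular form $\sigma$ on $X$ pulls back to a regular form on $Y'\times F$, whose K\"unneth component in $H^{1,0}(Y')\otimes H^{1,0}(F)$ is $\sum\alpha_i\otimes e_i$. So the $\alpha_i$ are regular on $Y'$. Taking traces shows that they are regular on a resolution of $\wt Y$, which proves the claim.

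Let $\Delta'=(1-\frac1N)\lceil\Delta\rceil$, with $N\ge\deg\nu$ so large that $\Delta'\ge\Delta$. Then $\nu^*(K_Y+\Delta'|_Y)=K_{\wt Y}+\wt\Delta$. A divisor over $\Supp\Delta$ with ramification index $e$ has coefficient $1-e/N\ge0$ in $\wt\Delta$, so $(\wt Y,\wt\Delta)$ is a klt pair. By (M6) and (M4), $K_Y+\Delta'|_Y$ is abundant. By (M4) and (M3), the pair $(S,\Delta')$ has a good minimal model $S_1$ over $Q$. Let $S_1\to W$ be the contraction to its canonical model over $Q$.

\emph{Step 3: returning from $\Delta'$ to $\Delta$.} Let $\wh S$ be a common log resolution of $(S,\Delta')$ and $S_1$, with morphisms $q\colon\wh S\to S$ and $r\colon\wh S\to W$. For $m\gg0$,
\begin{equation}\label{eq-G}
q^*(K_S+\Delta'+mJ)\sim_\Q r^*H_W+G,
\end{equation}
where $H_W$ is ample and $G\ge0$ is exceptional over $S_1$. Since $\Delta$ and $\Delta'$ have the same support, $\Delta_\eps=\Delta-\eps(\Delta'-\Delta)$ is effective for small rational $\eps>0$. We have
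\[
(1+\eps)P=K_S+\Delta_\eps+(1+\eps-\eps m)J+\eps(K_S+\Delta'+mJ).
\]
Write $q^*(K_S+\Delta_\eps)+\eps G=K_{\wh S}+\Gamma-\Gamma'$, with $\Gamma,\Gamma'\ge0$ having no common component. For small $\eps$, the pair $(\wh S,\Gamma)$ is klt, $\Gamma'$ is $q$-exceptional, and
\begin{equation}\label{eq-final}
K_{\wh S}+\Gamma+r^*H\sim_\Q(1+\eps)q^*P+\Gamma'
\end{equation}
for an ample $\Q$-divisor $H$ on $W$.

Let $T$ be a general fiber of $r$. By \eqref{eq-final}, $(K_{\wh S}+\Gamma)|_T$ has $\kappa\ge0$. Adding to it the effective divisor $(1+\eps)q^*(\Delta'-\Delta)|_T$ gives, by \eqref{eq-G}, the class of $((1+\eps)G+\Gamma')|_T$. This last divisor is effective and exceptional over the corresponding fiber of $S_1\to W$. Hence $(K_{\wh S}+\Gamma)|_T$ has $\kappa=\kappa_\sigma=0$. By Lemma \ref{lemma-abundant} and \eqref{eq-final}, $P$ is abundant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
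The two conditions are clearly necessary. Assume that they hold. By Proposition \ref{prop-abundant}, $X$ has a $\Q$-factorial terminal minimal model $X_1$ with $K_{X_1}\sim_\Q0$. The effective divisor of $\sigma^n$ on $X_1$ is then zero. After blowing up $X$, we have morphisms $q\colon X\to X_1$ and $f\colon X\to\ov U$. The divisor $N=\dv(\sigma^n)$ on $X$ is effective, and its components are exactly the $q$-exceptional divisors.

Let $H$ be an effective very ample divisor on $\ov U$, and put $H_1=q_*f^*H$. For small rational $\eps>0$, the pair $(X_1,\eps H_1)$ is klt, and $N+\eps f^*H-\eps q^*H_1$ is effective and $q$-exceptional. By Lemma \ref{lemma-abundant}, $N+\eps f^*H$ is abundant. So by (M4), $(X_1,\eps H_1)$ has a good minimal model $X_2$, with a contraction
\[
X_2\to B:=\Proj\bigoplus_m R_m,\qquad R_m=H^0\bigl(X,m(N+\eps f^*H)\bigr),
\]
where $m$ runs over the multiples of a sufficiently divisible integer.

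By Remark \ref{rem-model}, every prime divisor of $M_U$ appears on $X$, and none is a component of $N$. So an element of $R_m$, viewed as a rational function, is regular on the general fiber of $\pi_U$ and comes from $U$. Since every prime divisor of $U$ is dominated by one of $M_U$, we get
\[
H^0(\ov U,m\eps H)\subset R_m\subset H^0(U,m\eps H).
\]
Thus $R_m$ defines an immersion of $U$, and $U$ is an open subset of $B$. The divisor of $\sigma^n$ on $X_2$ is zero and $\sigma$ is extendable, so $X_2\to B$ is a Lagrangian fibration birational to $\pi_U$. Hence $\sigma$ is minimal over every prime divisor of $B$. Theorem \ref{thm1}(1) now gives the compactification.

It remains to prove uniqueness. Let $M\to B$ be any symplectic compactification with $B$ projective. Lagrangian fibrations of projective symplectic varieties are equidimensional \cite{Mat00,Sch20}. Applying this to a composite $M\to B\to B'$, we see that
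\begin{itemize}
\item[$(*)$] every birational contraction $B\to B'$ is an isomorphism.
\end{itemize}
By (M5) there is a klt pair $(B,\Delta_B)$ with $K_B+\Delta_B\sim_\Q0$. By Theorem \ref{thm1}(1), $M^\circ$ also has a symplectic compactification over a small $\Q$-factorialization of $B$. That variety therefore satisfies $(*)$ as well, so $B$ is $\Q$-factorial. If an effective divisor $\Gamma$ on $B$ were not nef, the cone theorem for $(B,\Delta_B+\eps\Gamma)$ would give a birational contraction violating $(*)$. So every big divisor on $B$ is nef. It is then semiample by the base point free theorem, and ample by $(*)$.

The divisors $E$ with $\ord_E(\sigma^n)=0$ are the prime divisors of a terminalization of $M$, which is equidimensional over $B$. So the prime divisors of $B$ correspond exactly to the non-trivial restrictions of these valuations to $\C(U)$. This description does not involve $B$. Hence any two bases are isomorphic in codimension one. An ample divisor on one is big, and so ample, on the other. The identity of $U$ therefore extends to an isomorphism between them.
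\end{proof}

\end{document}
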